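\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage{enumerate}

\newcommand{\F}{\mathbf{F}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\an}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Bases, Nuclearity and Free Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}\maketitle

\begin{abstract}
We prove that a $C^*$-algebra with a completely bounded Schauder basis is
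nuclear. The converse being known, this characterizes nuclearity among
separable $C^*$-algebras. Likewise, a von Neumann algebra whose predual has
such a basis is injective. In particular, the reduced $C^*$-algebra and the
Fourier algebra of a non abelian free group have no completely bounded basis,
although both have the completely contractive approximation property. In the
opposite direction, we show that the reduced $C^*$-algebra of a free group has
an ordinary Schauder basis, as does every separable QWEP $C^*$-algebra with
the bounded approximation property.
\end{abstract}

\section{Introduction}

M. Riesz's theorem on the Hilbert transform amounts to saying that the
trigonometric system is a Schauder basis of $L^p(\T)$ for $1<p<\infty$. This
fails in $L^1(\T)$ and in $C(\T)$, but there one only has to change the system:
the Haar and Faber-Schauder functions are bases of these two spaces.

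In an operator space, one naturally asks that the partial sum projections be
uniformly completely bounded, and the basis is then called a \emph{cb-basis}.
Junge, Nielsen, Ruan and Xu \cite{JNRX} proved that every separable nuclear
$C^*$-algebra has one.

The test case outside the nuclear class is the free group $\F_n$,
$2\le n\le\infty$. Haagerup \cite{H79} showed in 1979 that $C^*_\lambda(\F_n)$
has the metric approximation property, and the approximating maps can be taken
completely contractive \cite{dCH}. For $1<p<\infty$, the non commutative spaces
$L^p(\hat\F_n)$ have cb-bases \cite{JNRX,JR}, and Mei and Ricard's free Hilbert
transforms \cite{MR} supply many completely bounded projections on them. These
results stop short of the endpoints. Partial sums over balls are already
unbounded for $p>3$ \cite{BF}. Liu and Ruan \cite{LR} built a completely
bounded frame of $C^*_\lambda(\F_2)$, which is a redundant substitute for a
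basis, and Mei and Vargas-Loaiza \cite{MV} study rearrangements that depend on
the element to be expanded. Mei, Ricard and Xu \cite{MRX} list the construction
of a Schauder basis of $C^*_\lambda(\F_n)$ among the fundamental open questions
of the subject.

We settle the basis problem for $C^*_\lambda(\F_n)$ in both categories, and the
answers are opposite. The main result (Theorem \ref{nuclear}) is that
\begin{center}
\emph{a separable $C^*$-algebra has a cb-basis if and only if it is nuclear.}
\end{center}
In fact, the identity of a non nuclear $C^*$-algebra is never a pointwise limit
of uniformly completely bounded finite rank \emph{projections}. The same holds
for the predual of a non injective von Neumann algebra. Thus Haagerup's
approximating maps cannot be replaced by idempotents, and $L^p(\hat\F_n)$,
$1\le p<\infty$, has a cb-basis exactly when $p>1$. The closest earlier results
characterize nuclearity by pavings with subspaces that are uniformly completely
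isomorphic to finite dimensional $C^*$-algebras, see \cite{JOR}. Here nothing
is assumed about the ranges of the projections, and these need not be close to
injective spaces, as the span of the free generators shows. An operator space
with the completely bounded approximation property and no cb-basis was
constructed by Oikhberg and Ricard \cite{OR}. To our knowledge, no such
$C^*$-algebra was known.

The second result (Theorem \ref{basis}) is that \emph{$C^*_\lambda(\F_n)$ has a
Schauder basis}. Its proof is much shorter. It combines an idea from Pisier's
work on seemingly injective algebras \cite{P20} with a construction going back
to Lusky \cite{Lu}.

The main theorem starts from an orthogonality argument. Let $P$ be a completely
bounded map and let $u_1,\dots,u_m$ be independent random unitaries. Let $\phi$
be the mean correlation of the word $u_1\cdots u_m$ with its image under $P$.
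Let $\psi_j$ be the same quantity for the \emph{folded} word, in which $u_j$ is
replaced by $u_j u_j'^*u_j''$ with $u_j',u_j''$ independent copies of $u_j$. Then
\begin{equation}\label{idea}
\sum_{j=1}^m|\phi-\psi_j|^2\le\|P\|_{cb}^2 .
\end{equation}
So if $P$ is close to the identity on long words, it is still close to it on
some longer words. For a smooth multiplier the losses add up and the process
ends. We show that for a projection they can be recovered, by replacing the
words with new ones extracted from its range. The process then never ends. In a
non amenable algebra, this is incompatible with finite rank. The new letters
are no longer unitaries, and most of the work goes into bringing them to a
normal form to which \eqref{idea} still applies. As in the work of Haagerup
\cite{H85} and Pisier \cite{P96} on injectivity, non amenability is measured by
the norm $\|\sum x_i\otimes\overline{x_i}\|$.

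Section 2 fixes the notation and defines the invariant that we iterate.
Section 3 proves the estimate on finite rank projections, Theorem \ref{key}.
The normal form is in Section 3.2, the recovery of losses in Section 3.3, and
the folding argument in Section 3.4. Section 4.1 deduces the characterization
of nuclearity, Section 4.2 constructs Schauder bases, and Section 4.3 returns
to free groups.

\section{Notations and preliminaries}

We refer to \cite{P03} for operator spaces and to \cite{BO} for nuclearity,
exactness and QWEP. Matrices are finite and possibly rectangular, and we freely
add zero rows and columns to them. Linear maps act on matrices entrywise.

Let $\M$ be a von Neumann algebra. A \emph{tuple} is a family
$B=(B(w))_{w\in W}$ of matrices over $\M$ of the same size, indexed by a finite
alphabet $W$. Put
$$\|B\|_c=\Big\|\sum_wB(w)^*B(w)\Big\|^{\frac12},\quad
\|B\|_r=\|B^*\|_c,\quad
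\|B\|_{oh}=\Big\|\sum_wB(w)\otimes\overline{B(w)}\Big\|_{\min}^{\frac12}.$$
These are the norms of $B$ in the minimal tensor products with the column
space, the row space and $OH$ \cite{P96}. So each of them is multiplied by at
most $\|T\|_{cb}$ under a map $T$, and by at most $\|a\|\|a'\|$ under
$B\mapsto aBa'$. The norm of a direct sum is the maximum of the norms. The
product of two tuples is $BB'=(B(w)B'(w'))_{(w,w')\in W\times W'}$, and the
three norms are submultiplicative. For $u,\kappa>0$ let
$$|B|_{u,\kappa}=\max\Big\{\|B\|_c,\ \frac{\|B\|_r}{u},\
\frac{\|B\|_{oh}}{\kappa\sqrt u}\Big\}.$$
Then
\begin{equation}\label{mult}
|BB'|_{uu',\kappa\kappa'}\le|B|_{u,\kappa}|B'|_{u',\kappa'},\qquad
|B^*|_{1/u,\kappa}=u\,|B|_{u,\kappa}.
\end{equation}

A \emph{tensor of length $m$} is a tuple $x$ with alphabet
$W_1\times\cdots\times W_m$. For $0\le b\le m$, its \emph{flattening} $x_{(b)}$
is the block matrix $[x(w)]$ with rows indexed by $(w_1,\dots,w_b)$ and columns
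by $(w_{b+1},\dots,w_m)$. Such matrices are familiar from the operator valued
Haagerup inequality \cite{Bu} and the length reduction formula of \cite{MR}. We
set $\|x\|_{b,\infty}=\|x_{(b)}\|$. A \emph{dual tensor} $y$ is a normal
functional $x\mapsto\an{y,x}$ on tensors of a given size, and $\|y\|_{b,1}$ is
its norm with respect to $\|\cdot\|_{b,\infty}$.

A \emph{weight} is a sequence $t=(t_0,\dots,t_m)$ of positive numbers. Its
ratios are $u_j=t_{j-1}/t_j$. A tensor $x$ is \emph{$(t,\kappa)$-admissible} if
$$x=B_1\cdots B_m\quad\text{with}\quad\prod_{j=1}^m|B_j|_{u_j,\kappa}\le t_m,$$
where $B_j$ has alphabet $W_j$. This implies $\|x\|_{b,\infty}\le t_b$ for all
$b$. For a normal completely bounded map $P$ on $\M$, we define
$$\alpha_P(m,\kappa)=\sup|\an{y,Px}|.$$
The supremum runs over all alphabets, sizes and weights $t$, all
$(t,\kappa)$-admissible $x$ of length $m$, and all $y$ with
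$\|y\|_{b,1}\le1/t_b$ for $0\le b\le m$. By scaling, one may restrict to
\emph{normalized} weights, those with $\prod_bt_b=1$.

\begin{lemma}\label{easy}
\begin{enumerate}[(i)]
\item $\alpha_P(2m,\kappa)\le\alpha_P(m,\kappa^2)$.
\item If $P$ has finite rank, then $\alpha_P(m,\kappa)\to0$ as $\kappa\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), group the factors in pairs and use \eqref{mult}.

For (ii), write $P=\sum_if_i(\cdot)e_i$ and take $x,y$ as above. By
\eqref{mult}, $\|x\|_{oh}\le\kappa^m\sqrt{t_0t_m}$. On tuples $a$ of scalar
matrices, the functional $a\mapsto\an{y,a\otimes e_i}$ has norm at most
$\|e_i\|/t_0$ for $\|\cdot\|_r$, and at most $\|e_i\|/t_m$ for $\|\cdot\|_c$.
For scalar matrices, $\|\cdot\|_{oh}$ is the complex interpolation norm of
index $\frac12$ between these two norms \cite{P96}. Taking $a=f_i(x)$, we get
$|\an{y,Px}|\le\kappa^m\sum_i\|f_i\|\|e_i\|$.
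\end{proof}

We will interpolate between the $m+1$ flattenings. Put
$$\gamma=\frac1{m+1},\qquad\theta=(\theta_1,\dots,\theta_m)\ \text{ with }\
\theta_j=j\gamma,$$
$$\Omega=\{z\in\C^m:\ 0\le\re z_1\le\dots\le\re z_m\le1\},$$
$$\partial_b=\{z:\ \re z_j=0\text{ for }j\le b,\ \ \re z_j=1\text{ for }j>b\},
\qquad 0\le b\le m.$$
Note that the normalized weight with ratios $u_j$ is given by
\begin{equation}\label{weight}
t_b=\prod_{j\le b}u_j^{-\theta_j}\prod_{j>b}u_j^{1-\theta_j}.
\end{equation}
In the next lemma, it will matter that the points $z^b$ share their first
coordinates.

\begin{lemma}\label{lines}
Let $F$ be entire on $\C^m$ and bounded on $\Omega$, and let $q>1$. There are
$s_1,\dots,s_m\in\R$ and points $z^b\in\partial_b$ with $z^b_j=is_j$ for
$j\le b$, such that
$$|F(\theta)|^{m+1}\le q\prod_{b=0}^m|F(z^b)|.$$
In particular $|F(\theta)|\le\prod_b\sup_{\partial_b}|F|^\gamma$.
\end{lemma}
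\begin{proof}
Start with $p^0=\theta$. Suppose that $b<m$ and that $p^b$ satisfies
$p^b_j=is_j$ for $j\le b$ and $\re p^b_j=\frac{j-b}{m+1-b}$ for $j>b$. Keep the
first $b$ coordinates and, for $j>b$, put
$$z_j(\omega)=1-\omega\,\frac{m+1-j}{m-b}+i\operatorname{Im}p^b_j,
\qquad0\le\re\omega\le1 .$$
This strip lies in $\Omega$ and passes through $p^b$ at
$\omega=\frac{m-b}{m+1-b}$. Its side $\re\omega=0$ lies in $\partial_b$, and its
side $\re\omega=1$ consists of points of the form required for $p^{b+1}$. The
three lines theorem gives $z^b$ and $p^{b+1}$ on these sides with
$$|F(p^b)|^{m+1-b}\le q^{1/m}\,|F(z^b)|\,|F(p^{b+1})|^{m-b}.$$
Put $z^m=p^m$ and combine these inequalities.
\end{proof}

\section{Finite rank projections}

The goal of this section is the following estimate, in which the rank does not
appear.

\begin{thm}\label{key}
For every $C\ge1$ there are an integer $m$ and $\kappa>0$ such that
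$\alpha_P(m,\kappa)\le\frac12$ for every normal finite rank projection $P$ on a
von Neumann algebra with $\|P\|_{cb}\le C$.
\end{thm}

In Sections 3.1 to 3.4, $\M$ has a faithful normal tracial state, $P$ is a
normal projection on $\M$ with $\|P\|_{cb}\le C$, and $m\ge2$. We write $\Tr$
for the unnormalized extension of the trace to matrices. Dual tensors are
identified with tensors with entries in $L^1(\M)$ through
$\an{y,x}=\sum_w\Tr(y(w)^*x(w))$, so that $\|y\|_{b,1}=\|y_{(b)}\|_1$. The
projection $P_*$ on $L^1(\M)$ is defined by $\an{P_*y,x}=\an{y,Px}$. With
$\|\zeta\|_2=\an{\zeta,\zeta}^{1/2}$, we have
\begin{equation}\label{holder}
\|B\zeta B'\|_2\le\|B\|_c\|\zeta\|_2\|B'\|_r,\qquad
\|y'y''\|_{b,1}\le\|y'\|_2\|y''\|_2
\end{equation}
whenever $y'$ has length $b$. The letter $c$ stands for large constants that
depend only on $m$, $C$ and, when it is present, the parameter $\eps$.

\subsection{An interpolation norm}

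Fix the alphabets. For a dual tensor $y$ let
$$\|y\|_\theta=\inf_F\ \max_b\ \sup_{z\in\partial_b}\|F(z)\|_{b,1}.$$
Here $F$ runs over the entire functions with values in dual tensors of some
fixed size that are bounded on $\Omega$ and satisfy $F(\theta)=y$. We have
\begin{equation}\label{interp}
\|P_*y\|_\theta\le C\|y\|_\theta,\qquad
\|y\|_\theta\le\prod_b\|y\|_{b,1}^\gamma,\qquad
|\an{y,x}|\le\|y\|_\theta\prod_b\|x\|_{b,\infty}^\gamma .
\end{equation}
The first inequality is clear. For the second, take
$F(z)=y\prod_ju_j^{z_j-\theta_j}$, use \eqref{weight} and optimize over the
$u_j$. The third is Lemma \ref{lines} applied to $\an{F(\bar z),x}$.

Given $\kappa$ and a normalized weight $t$, we also use the seminorm
$$[y]=\sup\{|\an{y,x}|:\ x\text{ is $(t,\kappa)$-admissible}\}.$$
By \eqref{interp}, $[y]\le\|y\|_\theta$. The map $P$ does not preserve
products, but $P_*$ preserves the smallness of $[y]$.

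\begin{lemma}\label{small}
For $0<\delta\le1$,
$$[P_*y]\le(C/\delta)^m\,[y]+mC\delta^\gamma\,\|y\|_\theta .$$
\end{lemma}
\begin{proof}
Let $x$ be the image under $P$ of an admissible tensor. For $w_j\in W_j$, let
$X_j(w_j)$ be the matrix $[x(w)]$ with rows indexed by $(w_i)_{i<j}$ and
columns by $(w_i)_{i>j}$. Complete boundedness gives $\|x\|_{b,\infty}\le Ct_b$
and $|X_j|_{u_j,\kappa}\le Ct_j$.

For $1\le b<m$, let $\Pi_b$ and $\Pi_b'$ be the spectral projections of
$|x_{(b)}^*|$ and $|x_{(b)}|$ for the interval $(\delta t_b,\infty)$. Then
$\Pi_b=x_{(b)}k_b$ with $\|k_b\|\le(\delta t_b)^{-1}$. Let $\Pi_b$ and $\Pi'_b$
act on tensors by multiplying the $b$-th flattening on the left and on the
right respectively. Multiplying out from the right, we find that
$$x':=\Pi_1\cdots\Pi_{m-1}x=(X_1k_1)\cdots(X_{m-1}k_{m-1})X_m .$$
So $(\delta/C)^mx'$ is admissible.

The difference $x-x'$ is the sum of the tensors
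$v_b=\Pi_1\cdots\Pi_{b-1}(1-\Pi_b)x$, $1\le b<m$. Clearly
$\|v_b\|_{b,\infty}\le\delta t_b$, and $\|v_b\|_{a,\infty}\le Ct_a$ for $a>b$.
We have $\Pi_ix=x\Pi_i'$, and the actions of $\Pi_i$ and $\Pi'_{i'}$ commute for
$i\le i'$. Hence for $a<b$
$$v_b=\Pi_1\cdots\Pi_a\,x\,\Pi'_{a+1}\cdots\Pi'_{b-1}(1-\Pi_b'),$$
and again $\|v_b\|_{a,\infty}\le Ct_a$. By \eqref{interp},
$|\an{y,v_b}|\le C\delta^\gamma\|y\|_\theta$.
\end{proof}

\subsection{Chains}

A \emph{chain} $\xi$ of length $m$ consists of tuples $\xi_1,\dots,\xi_m$ and
positive invertible square matrices $\rho_0,\dots,\rho_m$ over $\M$, such that
$\|\rho_b\|_2=1$ and
$$\sum_w\xi_j(w)\xi_j(w)^*=\rho_{j-1}^2,\qquad
\sum_w\xi_j(w)^*\xi_j(w)=\rho_j^2 .$$
This is a version over $\M$ of the usual normal form of a finitely correlated
state \cite{FNW}. A sequence $\eta=(\eta_1,\dots,\eta_m)$ with the same
alphabets and sizes is \emph{dominated} by the chain if it satisfies these two
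relations with $\le$ in place of $=$. For $z\in\C$ put
$$\eta_j\an z=\rho_{j-1}^{-z}\,\eta_j\,\rho_j^{z-1},$$
so that
\begin{equation}\label{shift}
\eta_j\an z\,\rho_j^s=\rho_{j-1}^s\,\eta_j\an{z+s}.
\end{equation}
Domination means that $\|\eta_j\an z\|_c\le1$ for $\re z=0$ and
$\|\eta_j\an z\|_r\le1$ for $\re z=1$. For the chain itself and $s\in\R$,
summing over the alphabet gives
\begin{equation}\label{inv}
\sum\xi_j\an{is}\rho_j^2\,\xi_j\an{is}^*=\rho_{j-1}^2,\qquad
\sum\xi_j\an{1+is}^*\rho_{j-1}^2\,\xi_j\an{1+is}=\rho_j^2 .
\end{equation}
For $z\in\C^m$ we define
$$x_\eta(z)=\eta_1\an{z_1}\cdots\eta_m\an{z_m},\qquad
y_\eta(z)=\eta_1\an{-z_1}\cdots\eta_m\an{-z_m}\,\rho_m^2 .$$
These functions are entire and bounded on $\Omega$. By \eqref{shift}, for every
$b$,
\begin{equation}\label{yb}
y_\eta(z)=\big(\eta_1\an{-z_1}\cdots\eta_b\an{-z_b}\rho_b\big)
\big(\rho_b\,\eta_{b+1}\an{2-z_{b+1}}\cdots\eta_m\an{2-z_m}\big).
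\end{equation}

\begin{lemma}\label{chain}
Let $\eta$ be dominated by the chain $\xi$, and let
$\delta=\sum_j\|\xi_j-\eta_j\|_2$.
\begin{enumerate}[(i)]
\item For $z\in\partial_b$ we have $\|x_\eta(z)\|_{b,\infty}\le1$,
$\|y_\eta(z)\|_{b,1}\le1$ and $\|y_\xi(z)-y_\eta(z)\|_{b,1}\le\delta$.
\item $|\an{y_\xi(\theta),x_\eta(\theta)}-1|\le2\delta^\gamma$, and
$\|y_\xi(\theta)\|_\theta=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first two bounds in (i) follow from domination, \eqref{holder} and
\eqref{yb}. For the third, replace $\xi_j$ by $\eta_j$ in the first bracket of
\eqref{yb} one index at a time, starting from the left. By \eqref{inv}, the
$j$-th replacement costs at most $\|\xi_j-\eta_j\|_2$ in $\|\cdot\|_2$. Do the
same in the second bracket, starting from the right.

The function $\an{y_\xi(\bar z),x_\eta(z)}-1$ is bounded by $2$ on every
$\partial_b$. On $\partial_m$ it equals
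$\an{x_\xi(z)\rho_m,\,x_\eta(z)\rho_m-x_\xi(z)\rho_m}$, which we have just seen
is bounded by $\delta$. Lemma \ref{lines} gives the inequality in (ii). In
particular $\an{y_\xi(\theta),x_\xi(\theta)}=1$. If $F(\theta)=y_\xi(\theta)$,
we apply Lemma \ref{lines} to $\an{F(\bar z),x_\xi(z)}$ and obtain
$\|y_\xi(\theta)\|_\theta\ge1$. The reverse inequality follows from (i).
\end{proof}

Up to a scalar and a small error, every dual tensor comes from a chain.

\begin{lemma}\label{dense}
The positive multiples of the tensors $y_\xi(\theta)$ are dense in the space of
dual tensors, for the norm $\sum_w\|y(w)\|_1$ and hence for $\|\cdot\|_\theta$.
\end{lemma}
\begin{proof}
Let $y\ne0$ have entries in $\M$. Put
$$\M_b=M_n(\M)\otimes B(\ell_2(W_1))\otimes\cdots\otimes B(\ell_2(W_b)),$$
embedded in $\M_{b+1}$ by $a\mapsto a\otimes1$. Each $\M_b$ carries its own
trace $\Tr$. After adding zeros, we may assume that $y_{(m)}\in\M_m$. Let
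$r=2(m+1)$, and let $\nu$ be the infimum of
$\|a_0\|_r\cdots\|a_m\|_r\|a_{m+1}\|_2$ over all factorizations
$$y_{(m)}=a_0a_1\cdots a_ma_{m+1},\qquad
a_b\in\M_b\ \ (b\le m),\quad a_{m+1}\in\M_m .$$
By H\"older's inequality, $0<\nu<\infty$.

Let $s>0$ be small. Choose $y_{(m)}=\nu'a_0\cdots a_{m+1}$ with factors of norm
one and $\nu'\le(1+s^2)\nu$. Pushing the unitaries of the polar decompositions
to the right, we may assume that $a_0,\dots,a_m\ge0$. Put $\sigma_b=a_b^r$ for
$b\le m$, and $\sigma_{m+1}=a_{m+1}a_{m+1}^*$. For $h=h^*$ in the unit ball of
$\M_b$, replace the pair $(a_b,a_{b+1})$ by $(a_be^{-sh},e^{sh}a_{b+1})$. The
exponents are even integers, so expanding and using H\"older's inequality shows
that the two new norms are
$$1-s\Tr(\sigma_bh)+O(s^2)\quad\text{and}\quad1+s\Tr(\sigma_{b+1}h)+O(s^2).$$
The implied constants depend only on $m$. The product of these norms is at
least $(1+s^2)^{-1}$. Hence $\sigma_b$ is within $O(s)$ in $L^1$ of the partial
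trace of $\sigma_{b+1}$ onto $\M_b$. For $b=m$ this partial trace is
$\sigma_{m+1}$ itself.

Choose a positive invertible $\rho_m\in\M_m$ with $\|\rho_m\|_2=1$ and
$\|\rho_m^2-\sigma_{m+1}\|_1\le s$. Let $\rho_b^2\in\M_b$ be the partial traces
of $\rho_m^2$. They are invertible, and $\|\rho_b^2-\sigma_b\|_1=O(s)$. Recall
the generalized Powers-St\o rmer inequality:
$\|d^{1/p}-d'^{1/p}\|_p^p\le\|d-d'\|_1$ for $d,d'\ge0$ and $p\ge1$. Writing
$a_{m+1}=\sigma_{m+1}^{1/2}v$ with $v$ unitary, we deduce that
$$\|y_{(m)}-\nu\,\rho_0^\gamma\rho_1^\gamma\cdots\rho_m^\gamma\,\rho_mv\|_1\to0
\qquad\text{as }s\to0 .$$
For $w\in W_j$, let $E_j(w)$ be the scalar matrix that extracts the block of
rows whose last index is $w$. Put $\xi_j=E_j\rho_j$ for $j<m$ and
$\xi_m=E_m\rho_mv$. Together with $\rho_0,\dots,\rho_{m-1},v^*\rho_mv$, this is
a chain. We have
$$y_\xi(\theta)=\rho_0^\gamma E_1\rho_1^\gamma\cdots E_m\rho_m^{1+\gamma}v,$$
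and the $m$-th flattening of this tensor is
$\rho_0^\gamma\cdots\rho_m^\gamma\rho_mv$.
\end{proof}

Next we vary a single term of a chain. Fix $\kappa$, a normalized weight $t$, a
chain $\xi$ and an index $j$. For an $L^2$ tuple $\zeta$ of the same shape as
$\xi_j$, let $J\zeta$ be the tensor obtained from $y_\xi(\theta)$ by replacing
$\xi_j$ with $\zeta$ and keeping all the $\rho_b$. Let $\Gamma_j$ be the set of
tuples of this shape that can be written as $gDg'$, where $g,g'$ are matrices
over $\M$ and
$$\|g\|_{2/\theta_j}\le1,\qquad|D|_{u_j,\kappa}\le u_j^{-\theta_j},\qquad
\|g'\|_{2/(1-\theta_j)}\le1 .$$
This set is balanced. It is also convex, because $\sum_i\mu_ig_iD_ig_i'$ is the
product of the row $(\sqrt{\mu_i}g_i)$, the direct sum of the $D_i$ and the
column $(\sqrt{\mu_i}g_i')$.

\begin{lemma}\label{link}
We have $\|J\zeta\|_\theta\le\|\zeta\|_2$ and
$[J\zeta]\le\sup_{v\in\Gamma_j}|\an{\zeta,v}|$.
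\end{lemma}
\begin{proof}
Replace $\xi_j$ by $\zeta$ in $y_\xi(z)$, and let $z\in\partial_b$. Using
\eqref{shift}, move the two factors $\rho_m$ to the positions $b$ and $j$. If
$b<j$, we get the product of $\xi_1\an{-z_1}\cdots\xi_b\an{-z_b}\rho_b$ and
$$\prod_{b<i<j}\xi_i\an{1-z_i}\ \big(\zeta\an{1-z_j}\rho_j\big)\
\prod_{i>j}\xi_i\an{2-z_i}.$$
If $b\ge j$, we get the product of
$$\prod_{i<j}\xi_i\an{-z_i}\ \big(\zeta\an{-z_j}\rho_j\big)\
\prod_{j<i\le b}\xi_i\an{1-z_i}$$
and $\rho_b\prod_{i>b}\xi_i\an{2-z_i}$. In both cases \eqref{holder} bounds
the norm $\|\cdot\|_{b,1}$ by $\|\zeta\|_2$. This is the first claim.

For the second, let $B_1\cdots B_m$ be admissible. By \eqref{weight} we may
assume that $|B_i|_{u_i,\kappa}\le u_i^{-\theta_i}$ for all $i$, so that
$\|B_i\|_c^{1-\theta_i}\|B_i\|_r^{\theta_i}\le1$. We have
$$J\zeta=\rho_0^\gamma\,\xi_1\an0\,\rho_1^\gamma\cdots\xi_{j-1}\an0\,
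\rho_{j-1}^\gamma\ \zeta\ \rho_j^\gamma\,\xi_{j+1}\an1\cdots
\xi_m\an1\,\rho_m^\gamma .$$
Therefore $\an{J\zeta,B_1\cdots B_m}=\an{\zeta,g_jB_jg_j'}$, where
$g_1=\rho_0^\gamma$, $g'_m=\rho_m^\gamma$ and
$$g_{i+1}=\rho_i^\gamma\sum_w\xi_i\an0(w)^*g_iB_i(w),\qquad
g'_{i-1}=\sum_wB_i(w)g_i'\,\xi_i\an1(w)^*\,\rho_{i-1}^\gamma .$$
The map that sends $g$ to the column $(gB_i(w))_w$ has norm at most $\|B_i\|_c$
on $L^\infty$ and at most $\|B_i\|_r$ on $L^2$. So it is a contraction on
$L^{2/\theta_i}$. H\"older's inequality and induction give
$\|g_i\|_{2/\theta_i}\le1$. Symmetrically, $\|g_i'\|_{2/(1-\theta_i)}\le1$. Thus
$g_jB_jg_j'\in\Gamma_j$.
\end{proof}

Finally, we decompose tuples into diagonals. Write $\log\rho_b=n_b+h_b$, where
$n_b$ is the integer part and $0\le h_b\le1$. For a tuple $\zeta$ of the shape
of $\xi_j$ and $k\in\Z$, put
$$\zeta^{[k]}=\int_0^1e^{2\pi is(n_{j-1}-k)}\,\zeta\,e^{-2\pi isn_j}\,ds .$$
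Finitely many of these are non zero. They are orthogonal and their sum is
$\zeta$. Moreover
$\rho_{j-1}^{-z}\zeta^{[k]}\rho_j^z=e^{-kz}e^{-zh_{j-1}}\zeta^{[k]}e^{zh_j}$.
Hence, for each of the norms $\|\cdot\|_c,\|\cdot\|_r,\|\cdot\|_{oh},\|\cdot\|_2$,
\begin{equation}\label{diag}
\|\zeta^{[k]}\an z\|\le e^{|\re(z-z')|}\,e^{-k\re(z-z')}\,\|\zeta\an{z'}\|,
\qquad z,z'\in\C .
\end{equation}

\subsection{Recovering the losses}

The next proposition is the only step that uses $P^2=P$. It turns an
arbitrarily small correlation into a correlation at least $\frac12$.

\begin{prop}\label{normal}
Let $\eps>0$ and $K\ge2$, and assume that $\alpha_P(m,\kappa)>1/K$. Then there
are a chain $\xi$, a sequence $\eta$ dominated by it, numbers $u_j>0$ and an
integer $N\le c\log K$ such that
\begin{enumerate}[(i)]
\item $|\an{y_\xi(\theta),Px_\eta(\theta)}|\ge\frac12$;
\item $\|\xi_j-\eta_j\|_2\le\eps$, and $\eta_j^{[k]}=0$ unless
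$|k-\log u_j|\le N$;
\item $|\eta_j\an z|_{u_j,\kappa}\le K^cu_j^{-\re z}$ for $-1\le\re z\le2$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $2(m\eps)^\gamma\le\frac14$. Let $\sigma\in(0,\frac1{10})$ be
small in terms of $\eps$.

\medskip\noindent\emph{Step 1: choice of the chain.}
By the assumption and \eqref{interp}, there are alphabets and a normalized
weight $t$ such that
$$\mu:=\sup\{[y]:\ P_*y=y,\ \|y\|_\theta\le1\}\ge\frac1{CK}.$$
Let $u_j$ be the ratios of $t$. Fix $y=P_*y$ with $\|y\|_\theta\le1$ and
$[y]\ge\mu/2$. Consider the non decreasing function
$$f(s)=\inf\{\|y_0\|_\theta+s[y_1]:\ y=y_0+y_1\}\le1 .$$
Put $\beta=\gamma/(2m)$. For $s\ge1$, Lemma \ref{small} with
$\delta=s^{-1/(2m)}$ shows that
\begin{equation}\label{bad}
\|y_1\|_\theta\le3\ \text{ and }\ [y_1]\le2/s\quad\Longrightarrow\quad
[P_*y_1]\le cs^{-\beta}.
\end{equation}
If $y=y_0+y_1$ and $\|y_0\|_\theta+s[y_1]\le1$, it follows that
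$$\mu/2\le[P_*y_0]+[P_*y_1]\le\mu C\|y_0\|_\theta+cs^{-\beta}.$$
So $f(s)\ge\frac1{4C}$ for $s\ge s_0:=K^{c_0}$, provided that the constant $c_0$
is large enough. We will impose two further lower bounds on $c_0$, both
depending only on $m,C,\eps$.

Let $s_{i+1}=s_i^{(m+1)/\beta}$. All the values $f(s_i)$ lie in
$[\frac1{4C},1]$. So $f(s_{i+1})\le(1+\sigma)f(s_i)$ for some $i$ bounded in
terms of $C$ and $\sigma$. Put $s=s_i$ and $S=s_{i+1}$, and note that
$s\le K^c$. By Lemmas \ref{dense} and \ref{chain} (ii), there are a chain $\xi$
and $\nu>0$ such that
$$y=\nu\,y_\xi(\theta)+y_1,\qquad\nu+S[y_1]\le(1+2\sigma)f(s).$$
For $c_0$ large, this gives $s[y_1]\le\sigma f(s)$. Since
$f(s)\le\nu+s[y_1]$, we also get $\nu\ge(1-\sigma)f(s)\ge\frac1{8C}$.

\medskip\noindent\emph{Step 2: each $\xi_j$ is close to a multiple of $\Gamma_j$.}
Let $\zeta$ be the point nearest to $\xi_j$ in the $L^2$ closure of
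$\frac s\sigma\Gamma_j$, and put $\zeta'=\xi_j-\zeta$. For every $v$ in this
convex balanced set, $|\an{\zeta',v}|\le\re\an{\zeta',\zeta}$. Moreover
$$1=\|\zeta\|_2^2+\|\zeta'\|_2^2+2\re\an{\zeta',\zeta}.$$
Lemma \ref{link} thus gives $[J\zeta']\le\sigma/s$. We test $f(s)$ on the
decomposition $y=\nu J\zeta+(\nu J\zeta'+y_1)$ and find
$$f(s)\le(1+2\sigma)f(s)\,(\|\zeta\|_2+\sigma)+\sigma f(s).$$
Hence $\|\zeta\|_2\ge1-4\sigma$, and so $\|\zeta'\|_2^2\le8\sigma$. We conclude
that there is a tuple $\chi=gDg'$ with
$$\|\xi_j-\chi\|_2\le3\sqrt\sigma,\quad
\|g\|_{2/\theta_j}\le1,\quad\|g'\|_{2/(1-\theta_j)}\le1,\quad
|D|_{u_j,\kappa}\le\tfrac s\sigma\,u_j^{-\theta_j}.$$

\medskip\noindent\emph{Step 3: construction of $\eta_j$.}
We first restore domination. Define positive invertible matrices $a,a'$ by
\begin{align*}
a^2&=\rho_{j-1}^2+\Big|\sum\chi\chi^*-\rho_{j-1}^2\Big|
+\sigma(gg^*)^{1/\theta_j},\\
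a'^2&=\rho_j^2+\Big|\sum\chi^*\chi-\rho_j^2\Big|
+\sigma(g'^*g')^{1/(1-\theta_j)},
\end{align*}
and put $\chi'=\rho_{j-1}a^{-1}\chi\,a'^{-1}\rho_j$. The matrices
$\rho_{j-1}a^{-1}$ and $a'^{-1}\rho_j$ are contractions. Since
$\sum\chi\chi^*\le a^2$ and $\sum\chi^*\chi\le a'^2$, we get
$$\sum\chi'\chi'^*\le\rho_{j-1}^2,\qquad\sum\chi'^*\chi'\le\rho_j^2 .$$
By the Powers-St\o rmer inequality,
$$\|(\rho_{j-1}a^{-1}-1)\xi_j\|_2=\|\rho_{j-1}a^{-1}(\rho_{j-1}-a)\|_2
\le\|a^2-\rho_{j-1}^2\|_1^{1/2}=O(\sigma^{1/4}).$$
The same holds on the right. So $\|\xi_j-\chi'\|_2\le\eps/2$ if $\sigma$ is
small enough. Furthermore
$$\chi'\an{\theta_j}=\big(\rho_{j-1}^{1-\theta_j}a^{\theta_j-1}\big)
\big(a^{-\theta_j}g\big)\,D\,\big(g'a'^{\,\theta_j-1}\big)
\big(a'^{-\theta_j}\rho_j^{\theta_j}\big).$$
By operator monotonicity of the powers of exponent less than one, the four
brackets have norms at most $1$, $\sigma^{-\theta_j/2}$,
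$\sigma^{-(1-\theta_j)/2}$ and $1$. With $L=s\sigma^{-3/2}\le K^c$, we obtain
\begin{equation}\label{good}
|\chi'\an{\theta_j}|_{u_j,\kappa}\le L\,u_j^{-\theta_j}.
\end{equation}

We now remove the distant diagonals. By \eqref{good},
$$\|\rho_{j-1}^{-\theta_j}\chi'\rho_j^{\theta_j}\|_2\le Lu_j^{-\theta_j},
\qquad
\|\rho_{j-1}^{1-\theta_j}\chi'\rho_j^{\theta_j-1}\|_2\le Lu_j^{1-\theta_j}.$$
Applying \eqref{diag} to $\chi'\rho_j$, we get
$\|\chi'^{[k]}\|_2\le eL\,e^{-\gamma|k-\log u_j|}$. Let $k_j$ be the integer
part of $\log u_j$ and put
$$\eta_j=\sum_{|k-k_j|<N}\Big(1-\frac{|k-k_j|}N\Big)\chi'^{[k]}.$$
The diagonals are orthogonal and $\|\chi'\|_2\le1$. So there is $N\le c\log K$
such that $\|\eta_j-\chi'\|_2\le\eps/2$ for all $j$. This proves (ii).

The Fej\'er kernel is positive, so $\eta_j$ is an average of tuples $v\chi'v'$
with unitaries $v,v'$ that commute with $\rho_{j-1},\rho_j$ respectively. Hence
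$\eta$ is dominated by the chain, and $\eta_j$ satisfies \eqref{good}. Summing
\eqref{diag} with $z'=\theta_j$ over the diagonals of $\eta_j$ gives (iii).

\medskip\noindent\emph{Step 4: the correlation.}
Let $x=x_\eta(\theta)$. By \eqref{good} and \eqref{weight}, $L^{-m}x$ is
admissible. The equality $\an{y,Px}=\an{y,x}$ reads
$$\nu\an{y_\xi(\theta),Px}=\nu\an{y_\xi(\theta),x}+\an{y_1-P_*y_1,x}.$$
By \eqref{bad} applied with $S$, the last term has modulus at most
$cL^mS^{-\beta}\le c/s$. This constant $c$ does not depend on $c_0$, so the term
is at most $\frac1{32C}\le\frac\nu4$ for $c_0$ large. Finally
$|\an{y_\xi(\theta),x}|\ge\frac34$ by Lemma \ref{chain} (ii). This proves (i).
\end{proof}

\begin{corollary}\label{reset}
If $K\ge2$ and $\alpha_P(m,\kappa)>1/K$, then
$\alpha_P(m,K^c\kappa)>(c\log K)^{-c}$.
\end{corollary}
\begin{proof}
Apply Proposition \ref{normal} with $\eps=1/(4Cm)$. Lemmas \ref{chain} (i) and
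\ref{lines} give $|\an{y_\eta(\theta),Px_\eta(\theta)}|\ge\frac14$. Expand both
tensors into diagonals. We find integers $k_j,l_j$, within $N$ of $\log u_j$,
such that
$$x=\prod_j\eta_j^{[k_j]}\an{\theta_j},\qquad
y=\Big(\prod_j\eta_j^{[l_j]}\an{-\theta_j}\Big)\rho_m^2$$
satisfy $|\an{y,Px}|\ge\delta:=\frac14(2N+1)^{-2m}$. Let $t$ and $t'$ be the
normalized weights with ratios $e^{k_j}$ and $e^{l_j}$.

We use \eqref{diag} with $z'=0$ for column norms, $z'=1$ for row norms and
$z'=\theta_j$ for $\|\cdot\|_{oh}$. This gives
$$\big|\eta_j^{[k_j]}\an{\theta_j}\big|_{e^{k_j},K^c\kappa}\le
e\cdot e^{-k_j\theta_j},$$
so $e^{-m}x$ is $(t,K^c\kappa)$-admissible. In the same way, \eqref{yb} and
\eqref{weight} give $\|y\|_{b,1}\le e^m/t_b'$.

It follows that $\delta\le Ce^{2m}t_b/t_b'$ for every $b$. The product of the
$m+1$ quotients $t_b/t_b'$ is $1$, so each of them is at most
$(Ce^{2m}/\delta)^m$. Therefore $\|y\|_{b,1}\le c\,\delta^{-m}/t_b$ for all $b$,
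and $\alpha_P(m,K^c\kappa)\ge\delta^{m+1}/c$.
\end{proof}

\subsection{Folding}

For $1\le j\le m$, the \emph{folded chain}
$$\xi^{(j)}=(\xi_1,\dots,\xi_{j-1},\ \xi_j,\ \xi_j^*,\ \xi_j,\
\xi_{j+1},\dots,\xi_m)$$
is a chain of length $m+2$, with matrices
$\rho_0,\dots,\rho_j,\rho_{j-1},\rho_j,\dots,\rho_m$. If $\xi$ dominates $\eta$,
then $\xi^{(j)}$ dominates the sequence $\eta^{(j)}$ defined in the same way.
For the reversed term we have
\begin{equation}\label{adj}
\eta_j^*\an z=\big(\eta_j\an{1-\bar z}\big)^* .
\end{equation}

\begin{prop}\label{fold}
Let $m\ge(24C)^2$, let $\eta$ be dominated by a chain $\xi$ of length $m$, and
assume that $|\an{y_\xi(\theta),Px_\eta(\theta)}|\ge\frac12$. Then there are
$j$ and $z\in\partial_j\subset\C^{m+2}$ such that
$$|\an{y_{\xi^{(j)}}(\bar z),Px_{\eta^{(j)}}(z)}|\ge\tfrac14 .$$
\end{prop}
\begin{proof}
Apply Lemma \ref{lines} with $q=2$ to $F(z)=\an{y_\xi(\bar z),Px_\eta(z)}$, and
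put $\phi_b=F(z^b)$. By the arithmetic-geometric mean inequality,
\begin{equation}\label{mean}
\sum_{b=0}^m|\phi_b|\ge\frac{m+1}3 .
\end{equation}
Put $S_j=\xi_j\an{is_j}$ and $T_j=\eta_j\an{is_j}$. These tuples do not depend
on $b$ and have column norm at most $1$. By \eqref{yb},
$$\phi_b=\an{S_1\cdots S_b\,\rho_b^2\,R_b,\ P(T_1\cdots T_b\,Q_b)},$$
where $R_b$ and $Q_b$ are the products of the last $m-b$ factors and have row
norm at most $1$. For $b<m$ let
$$\psi_b=\an{S_1\cdots S_{b+1}\,\rho_{b+1}^2\,S_{b+1}^*R_b,\
P(T_1\cdots T_{b+1}T_{b+1}^*Q_b)}.$$
All products here are products of tuples, so both tensors have length $m+2$. By
\eqref{adj}, $\psi_b$ is the pairing in the statement for $j=b+1$ and
$$z=(is_1,\dots,is_{b+1},\,1+is_{b+1},\,z^b_{b+1},\dots,z_m^b).$$
We claim that
\begin{equation}\label{bessel}
\sum_{b=0}^{m-1}|\phi_b-\psi_b|^2\le C^2 .
\end{equation}
Since $|\phi_m|\le C$, \eqref{mean} and \eqref{bessel} give
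$\sum_b|\psi_b|\ge\frac m3-2C\sqrt m\ge\frac m4$, which proves the proposition.

To prove \eqref{bessel}, let $\M$ act on $L^2(\M)$ by left multiplication. By
the factorization theorem for completely bounded maps, $P(a)=V_1^*\pi(a)V_2$,
where $\pi$ is a representation of $\M$ on a Hilbert space $\mathcal K$ and
$\|V_1\|\|V_2\|\le C$. For matrices $a,a',d,d'$ over $\M$ of compatible sizes,
the trace property gives
\begin{equation}\label{split}
\Tr\big((aa')^*P(dd')\big)=\big\langle\pi(d)^*V_1a,\ \pi(d')V_2a'^*\big\rangle .
\end{equation}
On the right, $V_1$ and $V_2$ act entrywise, and the scalar product is that of
matrices with entries in $\mathcal K$.

We define tuples of such matrices, indexed by $W_{b+1}\times\cdots\times W_m$.
Let $\mathbf T_{b+1}$ be the operator $v\mapsto\pi(T_{b+1})v$, from tuples
indexed by $W_{b+2}\times\cdots\times W_m$ to tuples indexed by
$W_{b+1}\times\cdots\times W_m$. It is a Hilbert space contraction because
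$\|T_{b+1}\|_c\le1$. Put
$$\Xi_0=V_1(S_1\cdots S_m\rho_m),\qquad\Xi_{b+1}=\mathbf T_{b+1}^*\Xi_b,$$
$$H_b=\sum_w\pi(Q_b(w))\,V_2\big(R_b(w)^*S_{b+1}\cdots S_m\rho_m\big).$$
Then $\|\Xi_0\|\le\|V_1\|$ and $\|H_b\|\le\|V_2\|$. By \eqref{inv}, for every
$b$,
$$\rho_b^2=\sum_v(S_{b+1}\cdots S_m)(v)\,\rho_m\cdot
\rho_m\,(S_{b+1}\cdots S_m)(v)^* .$$
Insert this formula in $\phi_b$, and the formula for $\rho^2_{b+1}$ in $\psi_b$.
Then apply \eqref{split}, cutting the first tensor between the two factors
$\rho_m$. Cut the second tensor after $T_b$ in the case of $\phi_b$, and after
$T_{b+1}$ in the case of $\psi_b$. We obtain
$$\phi_b=\an{\Xi_b,H_b},\qquad
\psi_b=\an{\Xi_{b+1},\mathbf T_{b+1}^*H_b}
=\an{\mathbf T_{b+1}\mathbf T_{b+1}^*\Xi_b,H_b}.$$
As $0\le1-\mathbf T_{b+1}\mathbf T_{b+1}^*\le1$, it follows that
$$|\phi_b-\psi_b|^2\le\|V_2\|^2\,
\|(1-\mathbf T_{b+1}\mathbf T_{b+1}^*)\Xi_b\|^2
\le\|V_2\|^2\big(\|\Xi_b\|^2-\|\Xi_{b+1}\|^2\big).$$
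Summing over $b$ gives \eqref{bessel}.
\end{proof}

\begin{corollary}\label{longer}
If $m\ge(24C)^2$, $K\ge2$ and $\alpha_P(m,\kappa)>1/K$, then
$\alpha_P(m+2,\kappa)>K^{-c}$.
\end{corollary}
\begin{proof}
Apply Proposition \ref{normal} with $\eps=1/(8C(m+2))$, and then Proposition
\ref{fold}. Put $\eta'=\eta^{(j)}$. By Lemma \ref{chain} (i) for the folded
chain,
$$|\an{y_{\eta'}(\bar z),Px_{\eta'}(z)}|\ge\tfrac18 .$$
Let $(u'_i)=(u_1,\dots,u_j,u_j^{-1},u_j,\dots,u_m)$. By \eqref{mult} and
\eqref{adj}, all the terms of $\eta'$ satisfy Proposition \ref{normal} (iii)
with respect to the numbers $u_i'$. Consider the weight
$$t_b=\prod_i(u_i')^{-\re z_i}\prod_{i>b}u_i',\qquad0\le b\le m+2 .$$
Then $K^{-c}x_{\eta'}(z)$ is $(t,\kappa)$-admissible. By \eqref{yb},
$$\|y_{\eta'}(\bar z)\|_{b,1}\le
\prod_{i\le b}\|\eta'_i\an{-\bar z_i}\|_c\prod_{i>b}\|\eta_i'\an{2-\bar z_i}\|_r
\le\frac{K^c}{t_b}$$
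for every $b$. The result follows.
\end{proof}

\subsection{Proof of Theorem \ref{key}}

Assume first that $\M$ has a faithful normal tracial state. Fix an even
$m\ge(24C)^2$. All the constants below depend only on $C$. With $c$ as in
Corollary \ref{reset}, choose $K_0\ge2$ such that $(c\log K)^c\le K/2$ for all
$K\ge K_0$.

Suppose that $\alpha_P(m,\kappa)>1/K_0$. Applying Corollary \ref{longer} $m/2$
times, we get $\alpha_P(2m,\kappa)>1/K_1$ for some constant $K_1$. So
$\alpha_P(m,\kappa^2)>1/K_1$ by Lemma \ref{easy} (i). A bounded number of
applications of Corollary \ref{reset} brings $K_1$ back to $K_0$. Thus there is
a constant $L$ such that, for every $\kappa>0$,
$$\alpha_P(m,\kappa)>\frac1{K_0}\quad\Longrightarrow\quad
\alpha_P(m,L\kappa^2)>\frac1{K_0}.$$
Take $\kappa=1/(2L)$. If $\alpha_P(m,\kappa)>\frac12$, then by iteration
$\alpha_P(m,\kappa_i)>1/K_0$ for a sequence $\kappa_i\to0$. This contradicts
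Lemma \ref{easy} (ii).

Now let $P$ act on an arbitrary von Neumann algebra $\N$. Let $m,\kappa$ be
given by the tracial case for the constant $2C$. Suppose that
$|\an{y,P(B_1\cdots B_m)}|>\frac12$, with $y$ and the $B_j$ as in the definition
of $\alpha_P(m,\kappa)$.

The $\sigma$-finite projections $e$ of $\N$ increase to $1$. Eventually they
contain the left and right supports of the finitely many normal functionals
that define $P$ and $y$. Replacing $\N$, $P$, $B_j$ by $e\N e$, $eP(\cdot)e$,
$eB_je$ for a large $e$, we may assume that $\N$ is $\sigma$-finite.

By Haagerup's reduction theorem \cite[Theorem 2.1]{HJX}, $\N$ is the range of a
normal conditional expectation $\Phi$ on a von Neumann algebra $\mathcal R$ with
the following property. There are normal conditional expectations $\Phi_n$ of
$\mathcal R$ onto subalgebras $\mathcal R_n$ that have faithful normal tracial
states, and $\Phi_n(a)\to a$ strongly for every $a\in\mathcal R$. Let $E$ be the
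range of $P$. The maps $G_n=P\Phi\Phi_n|_E$ converge to the identity of the
finite dimensional space $E$. So for large $n$,
$$P_n=\Phi_nG_n^{-1}P\Phi$$
is a normal finite rank projection on $\mathcal R_n$ with $\|P_n\|_{cb}\le2C$.
The tensors $x_n=\Phi_n(B_1)\cdots\Phi_n(B_m)$ are admissible for the same
weight, and $\an{y,\Phi P_nx_n}\to\an{y,P(B_1\cdots B_m)}$. Hence
$\alpha_{P_n}(m,\kappa)>\frac12$ for large $n$, a contradiction. \qed

\section{Bases}

\subsection{Completely bounded bases}

It remains to find admissible tensors in every non injective algebra.

\begin{lemma}\label{start}
Let $\N$ be a non injective von Neumann algebra, $m\ge1$ and $\kappa>0$. There
are a tuple $B$ of square matrices over $\N$ and a dual tensor $y$ of length
$m$ such that
$$|B|_{1,\kappa}\le1,\qquad\max_b\|y\|_{b,1}\le1,\qquad
|\an{y,B^m}|>\tfrac12 .$$
\end{lemma}
\begin{proof}
Let $\mathcal C$ be the core of $\N$. It is semifinite, and by Takesaki duality
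its crossed product by the dual action is $\N\bar\otimes B(L^2(\R))$. So
$\mathcal C$ is not injective, and it has a non injective corner
$e\mathcal Ce$ with a faithful normal tracial state $\tau$. By Haagerup's
criterion \cite[Lemma 2.2]{H85}, after cutting this corner by a central
projection, there are unitaries $v_1,\dots,v_n\in e\mathcal Ce$ with
$\|\sum_iv_i\otimes\overline{v_i}\|<n$.

Let $D$ be a high power of the tuple $(v_i/\sqrt n)_i$, so that
$|D|_{1,\kappa}\le1$. Put
$$\an{y',x}=\sum_w\tau\big(D^m(w)^*ex(w)e\big).$$
Then $\an{y',D^m}=1$, and $\|y'\|_{b,1}\le1$ by \eqref{holder}.

The crossed product sits in $\mathcal C\bar\otimes B(L^2(\R))$, and it contains
$\mathcal C$ through the map $\iota$ that sends an element to its orbit under
the dual action. Slice by unit vectors of $L^2(\R)$ supported near $0$. This
gives normal unital completely positive maps
$\Psi:\N\bar\otimes B(L^2(\R))\to\mathcal C$ such that $\Psi\iota$ tends to the
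identity in the point weak-$*$ topology. For a suitable $\Psi$, the tuple
$\iota(D)$ and the functional $y'\circ\Psi$ satisfy the three inequalities over
$\N\bar\otimes B(L^2(\R))$. Compressing by a large finite rank projection of
$L^2(\R)$ finishes the proof.
\end{proof}

\begin{thm}\label{nuclear}
\begin{enumerate}[(i)]
\item Let $\A$ be a $C^*$-algebra. If a net of finite rank projections $P_i$ on
$\A$ with $\sup_i\|P_i\|_{cb}<\infty$ converges pointwise to the identity, then
$\A$ is nuclear. Consequently, a separable $C^*$-algebra has a cb-basis if and
only if it is nuclear.
\item If the predual of a von Neumann algebra $\N$ admits such a net, in
particular if it has a cb-basis, then $\N$ is injective.
\end{enumerate}
\end{thm}
\begin{proof}
Let $m,\kappa$ be given by Theorem \ref{key} for $C=\sup_i\|P_i\|_{cb}$. We use
the constant weight $t_b=1$.

(ii) The adjoints $P_i^*$ are normal finite rank projections on $\N$, and they
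converge to the identity in the point weak-$*$ topology. If $\N$ is not
injective, Lemma \ref{start} gives $|\an{y,P_i^*(B^m)}|>\frac12$ for large $i$.
This contradicts Theorem \ref{key}.

(i) Suppose that $\A$ is not nuclear. Then $\N=\A^{**}$ is not injective. Take
$B$ and $y$ from Lemma \ref{start}. The algebra $\A$ has the completely bounded
approximation property, so it is exact, and it is therefore locally reflexive
by Kirchberg's theorem (see \cite[Chapters 9 and 12]{BO}). The norm
$|\cdot|_{1,\kappa}$ is that of the minimal tensor product with a finite
dimensional operator space. So $B$ is a weak-$*$ limit of tuples $D$ over $\A$
with $|D|_{1,\kappa}\le1$. By convexity it is also a strong limit of such
tuples, and one of them satisfies $|\an{y,D^m}|>\frac12$. Then
$|\an{y,P_i^{**}(D^m)}|>\frac12$ for large $i$, which again contradicts Theorem
\ref{key}.

Conversely, separable nuclear $C^*$-algebras have cb-bases by \cite{JNRX}.
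\end{proof}

\begin{corollary}
A countable discrete group $G$ is amenable if and only if $C^*_\lambda(G)$ has a
cb-basis. If the Fourier algebra of $G$ has a cb-basis, then $G$ is amenable.
\end{corollary}

\subsection{Schauder bases}

Without complete boundedness, the obstruction disappears.

\begin{thm}\label{basis}
Every separable QWEP $C^*$-algebra $\A$ with the bounded approximation property
has a Schauder basis.
\end{thm}
\begin{proof}
Type I algebras are nuclear and are covered by \cite{JNRX}. So we assume that
$\A$ is not of type I. Let $(a_n)$ be dense in $\A$.

\medskip\noindent\emph{Step 1: factorization through matrices} (compare
\cite{P20}). We claim that there is $\Lambda$ such that, for every finite
dimensional $E\subset\A$, there are maps $u:\A\to M_k$ and $v:M_k\to\A$ of norm
at most $\Lambda$ with $vu=id$ on $E$.

Write $\A$ as a quotient of a $C^*$-algebra $\mathcal B$ with the WEP. The
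inclusion $\mathcal B\subset\mathcal B^{**}$ factors contractively through some
$B(H)$. Hence the identity of $\mathcal B^{**}$ factors contractively through
$B(H)^{**}$, and so does the identity of its direct summand $\A^{**}$.

By the bounded approximation property, there are finite rank maps $T_1,T_2$ on
$\A$, of norm at most a fixed $\Lambda_0$, such that $T_1=id$ on $E$ and
$T_2=id$ on $E_1=T_1\A$. Put $E_2=T_2\A$. The inclusion $E_1\to E_2$ factors
through $\A^{**}$, hence through $B(H)^{**}$, with constant $\Lambda_0$.

For any Banach space $Z$, the principle of local reflexivity gives
$B(Z,E_2)^{**}=B(Z^{**},E_2)$ and $B(E_1,Z)^{**}=B(E_1,Z^{**})$. So a map
$E_1\to E_2$ that factors through $Z^{**}$ is a limit of maps that factor
through $Z$ with the same constant. We apply this to $Z=B(H)$, then to the
compact operators, and finally we truncate to matrices. The inclusion
$E_1\to E_2$ is thus a limit of maps that factor through matrix algebras with
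constant $\Lambda_0$. Compose such a map with $T_1$, and correct the error on
$E_1$ by an operator close to the identity of $\A$. This proves the claim.

\medskip\noindent\emph{Step 2: a basis in a larger space} (compare \cite{Lu}).
Choose inductively $u_n:\A\to M_{k_n}$ and $v_n:M_{k_n}\to\A$ as in Step 1, such
that $v_nu_n$ fixes $a_1,\dots,a_n$ and the ranges of $v_1,\dots,v_{n-1}$. Let
$Z=(\bigoplus_nM_{k_n})_{c_0}$ and
$$Y=\{(u_na+z_n)_n:\ a\in\A,\ z\in Z\}\subset
\Big(\bigoplus_nM_{k_n}\Big)_{\ell_\infty}.$$
For $y\in Y$, one recovers $a$ as $\lim_nv_ny_n$. So $Y$ is isomorphic to
$\A\oplus Z$. Put
$$Q_ny=(y_1,\dots,y_n,\,u_{n+1}v_ny_n,\,u_{n+2}v_ny_n,\dots),\qquad Q_0=0 .$$
These maps on $Y$ are uniformly bounded. They satisfy
$Q_nQ_{n'}=Q_{\min(n,n')}$ and converge pointwise to the identity. The $n$-th
coordinate is an isomorphism from the range of $Q_n-Q_{n-1}$ onto $M_{k_n}$,
with bounds independent of $n$. The matrix units, listed along the borders of
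growing squares, form bases of the spaces $M_k$ with uniformly bounded
constants. Concatenating these bases gives a basis of $Y$.

\medskip\noindent\emph{Step 3: $\A$ is isomorphic to $\A\oplus Z$.}
Since $c_0(Z)\oplus Z\simeq c_0(Z)$, it suffices to find a complemented copy of
$c_0(Z)$ in $\A$. Write $c_0(Z)=(\bigoplus_nM_{l_n})_{c_0}$. By Glimm's theorem
\cite[Sections 6.7 and 6.8]{Pe}, the CAR algebra is a quotient of a subalgebra
of $\A$. Hence so is its subalgebra
$\mathcal D=(\bigoplus_{n,i\ge1}M_{l_n})_{c_0}$.

The Choi-Effros theorem gives a contractive lifting $\varphi:\mathcal D\to\A$.
By Arveson's theorem, the coordinates of the quotient map extend to
contractions $\psi_{n,i}:\A\to M_{l_n}$. For each $n$, compactness gives
$i_n\ne i'_n$ such that $\psi_n=\psi_{n,i_n}-\psi_{n,i_n'}$ satisfies
$\|\psi_n(a_k)\|\le1/n$ for $k\le n$. Then $(\psi_n)_n$ maps $\A$ boundedly into
$c_0(Z)$. It is a left inverse of the restriction of $\varphi$ to the
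coordinates $(n,i_n)$.
\end{proof}

\subsection{Free groups}

\begin{corollary}
Let $2\le n\le\infty$.
\begin{enumerate}[(i)]
\item $C^*_\lambda(\F_n)$ has a Schauder basis, but it has no cb-basis.
\item For $1\le p<\infty$, $L^p(\hat\F_n)$ has a cb-basis if and only if $p>1$.
\item For every $C$ there is $d$ such that every projection $P$ on
$C^*_\lambda(\F_n)$ with $\|P\|_{cb}\le C$ that fixes the words of length $d$ in
the first two generators has infinite rank.
\end{enumerate}
\end{corollary}
\begin{proof}
The algebra $C^*_\lambda(\F_n)$ is QWEP \cite{K}, has the metric approximation
property \cite{H79} and is not nuclear. So (i) follows from Theorems
\ref{basis} and \ref{nuclear}. In (ii), the case $p>1$ is in \cite{JNRX,JR}, and
the case $p=1$ is Theorem \ref{nuclear} (ii).

For (iii), take $m,\kappa$ from Theorem \ref{key}. Let $W$ be the set of
positive words of length $l$ in the first two generators, and put
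$B(w)=2^{-l/2}\lambda_w$. By Fell's absorption principle and Haagerup's
inequality \cite{H79}, $\|B\|_{oh}^2\le(l+1)2^{-l/2}$. So $|B|_{1,\kappa}\le1$
for $l$ large. Let $y$ be the dual tensor defined by $B^m$ and the canonical
trace. If $P$ fixes the words of length $d=ml$, then $\an{y,P(B^m)}=1$. By
Theorem \ref{key}, $P^{**}$ cannot have finite rank.
\end{proof}

\begin{rem}
The basis in (i) is not explicit. Our arguments do not decide whether the group
elements themselves can be ordered so as to form a basis of $L^p(\hat\F_n)$ for
$1<p<\infty$, $p\ne2$.
\end{rem}

\end{document}
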